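\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{\bf Twisted sectors and the orbifold construction for compact unitary conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\T$ be a unitary conformal field theory in the sense of Segal, with discrete spectrum and a unique vacuum. We construct a canonical class $\omega\in H^3(\Aut\T,U(1))$.

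For any subgroup $G$ of $\Aut\T$ (possibly infinite and non-abelian), we prove that $\T$ extends to Riemann surfaces with flat $G$-bundles if and only if $\omega|_G=0$, and that the extensions then form a torsor over $H^2(G,U(1))$. An extension consists of twisted sectors together with twisted amplitudes in all genera, whose sewing converges absolutely.

When $G$ is finite and $\omega|_G=0$, we prove that the orbifold $\T/G$ is again a unitary conformal field theory with discrete spectrum and a unique vacuum. No rationality or cofiniteness condition is used.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

An orbifold is made from a conformal field theory and a finite group $G$ of its symmetries in two steps. One adjoins a twisted sector for each element of $G$, and one then keeps the $G$-invariant states. The prototype is the Moonshine Module \cite{FLM}, and the general prescription is due to Dixon, Harvey, Vafa and Witten \cite{DHVW}. Physical arguments \cite{Va,DW} predict exactly when it works: there should be one obstruction, an anomaly in $H^3(G,U(1))$, and one ambiguity, the discrete torsion in $H^2(G,U(1))$. Rationality plays no part in this prediction.

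The mathematical difficulty is that a symmetry is only an operator on the untwisted state space. The twisted sectors, their correlation functions and the convergence of sewing all have to be produced (see \cite{Hu}). The general results known to us obtain them from finiteness conditions on a chiral algebra or its modules. For $C_2$-cofinite vertex operator algebras, these include the existence and modularity theorems of \cite{DLM}, the fixed-point theory of \cite{Mi,CM,Mc}, recently extended to all finite groups by Riesen \cite{Ri}, and the holomorphic cyclic orbifolds of \cite{EMS}. M\"uger \cite{Mu} treats completely rational conformal nets. Working directly with twisted intertwining operators, Xu \cite{Xu} constructs $G$-crossed categories in the strongly rational case. Tan \cite{Ta} proves genus-zero convergence for finite abelian groups with cofiniteness conditions only on the modules, and raises the problem of going beyond such groups. Orbifolds can also be assembled from topological defect lines and their junctions \cite{FFRS}, but for an irrational theory these must be supplied as input.

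Here we prove the full prediction for every compact unitary conformal field theory $\T$ in the sense of Segal \cite{Se}. First, in Theorem~\ref{thm:anomaly}, we construct the anomaly $\omega\in H^3(\Aut\T,U(1))$ from the untwisted amplitudes alone.

Second, in Theorem~\ref{thm:main}, we consider any connected CW complex $X$ with a homomorphism $\rho:\pi_1X\to\Aut\T$. We show that $\T$ extends to surfaces with maps to $X$ exactly when $\rho^*\omega=0$, and that $H^2(X,U(1))$ then acts freely and transitively on the extensions. The case $X=BG$ gives the $G$-equivariant theory. Taking $X$ two-dimensional gives twisted sectors and convergent twisted correlation functions, in all genera, for arbitrary symmetries. These may be anomalous, non-commuting and of infinite order.

Third, in Proposition~\ref{prop:energy}, we show that the sector twisted by a non-trivial symmetry has strictly positive energy. Theorem~\ref{thm:orbifold} deduces that the orbifold by any finite anomaly-free group is again a compact unitary conformal field theory.

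These results assume unitarity, and they assume that the untwisted theory is given in all genera. They concern full theories, so they do not contain the results above on chiral intertwining operators. In exchange they need no differential equations, and they apply to irrational theories.

The idea is to pass to three dimensions. A flat bundle on a surface has an evident amplitude if it extends over a handlebody. We show that this amplitude depends only on the bordism class of the handlebody. Most of the remaining steps follow from the fact that only the vacuum passes through a long tube. Long tubes turn any filling into a handlebody, turn a twisted reflection into an untwisted one, and force the twisted state spaces to factorize.

Several tools are borrowed. Field theories over a space are modelled on \cite{Tu}, and the sum over bundles is that of \cite{DW,FQ}. Heegaard splittings were used in \cite{Ko} to obtain $3$-manifold invariants from rational theories. The reconstruction of state spaces from a positive form goes back to \cite{OS}. The exchange inequality in Lemma~\ref{lem:bounds} and the algebra of surfaces follow \cite{CDMW}. McNamara and Wang \cite{MW} study the reconstruction of unitary functorial theories from reflection positive partition functions in general, and Section~\ref{sec:sectors} is a direct argument of this kind. In our problem the twisted partition function and its positivity are not given; they are the subject of Sections~\ref{sec:anomaly} and~\ref{sec:positivity}.

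Sections~\ref{sec:notation} and~\ref{sec:setting} fix conventions and axioms. Sections~\ref{sec:anomaly} to~\ref{sec:sectors} construct and classify the extensions, Section~\ref{sec:orbifold} constructs the orbifold, and Section~\ref{sec:examples} gives examples.

\section{Notation and conventions}\label{sec:notation}

Inner products are conjugate-linear in the first variable. Tensor products of Hilbert spaces are completed, so $H'\otimes\ov H$ is the space of Hilbert--Schmidt operators $H\to H'$. If some factors of one tensor are contracted with conjugate factors of a second tensor, the result has norm at most the product of the two norms. Hence a finite network of tensors, none contracted with itself, has a value that depends continuously on the tensors.

A \emph{surface} is a compact Riemann surface, possibly disconnected, with a real-analytic parametrization of each boundary circle by $S^1$. A circle is \emph{outgoing} if its parametrization agrees with the boundary orientation, and \emph{incoming} otherwise. The conjugate surface $\ov\Sigma$ has the same parametrizations, so the two types are exchanged. Outgoing circles can be sewn to incoming ones, and we write $\cup$ for sewing. Let $\D$ be the unit disc, and let $A(t)=\{e^{-t}\le|z|\le1\}$ for $t>0$, with all circles parametrized by angle. Every boundary circle has a collar isomorphic to some $A(t)$. Capping all boundary circles of $\Sigma$ with $\D$ or $\ov\D$ gives a closed surface $\wh\Sigma$.

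We fix a \emph{conformal anomaly} $L$. This is a functorial assignment of complex lines to surfaces, together with isomorphisms
\[
L(\Sigma\sqcup\Sigma')\cong L(\Sigma)\otimes L(\Sigma'),\qquad L(\ov\Sigma)\cong\ov{L(\Sigma)},\qquad L(\check\Sigma)\cong L(\Sigma),
\]
where $\check\Sigma$ is obtained from $\Sigma$ by sewing. They are required to be associative, symmetric and mutually compatible. The usual examples are powers of the determinant line and its conjugate \cite{Se}. From now on every surface carries a \emph{weight}, that is, a non-zero element of $L(\Sigma)$. Weights multiply under sewing. When we cut a surface, we distribute its weight among the pieces in any way.

Groups are discrete, homology is integral, and manifolds are smooth, compact and oriented. Since $U(1)$ is divisible, characters of subgroups of abelian groups extend, and $H^k(X,U(1))=\operatorname{Hom}(H_k(X),U(1))$. We use the following standard facts.
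\begin{enumerate}
\item[(T1)] For $k=2,3$, the oriented bordism group $\Omega_k(X)$ equals $H_k(X)$ \cite{CF}.
\item[(T2)] Any two Heegaard splittings of a closed connected $3$-manifold become isotopic after stabilization (Reidemeister--Singer \cite{Si}).
\item[(T3)] Call a finite family of disjoint proper discs in a handlebody \emph{complete} if it cuts the handlebody into balls. Any two complete families are related by a sequence of isotopies and replacements of a complete family by a disjoint one (see \cite{Wa}).
\end{enumerate}

\section{The setting for the orbifold construction}\label{sec:setting}

\begin{definition}\label{def:cft}
A \emph{compact unitary conformal field theory} $\T$ consists of a Hilbert space $H$ and, for each surface $\Sigma$, an \emph{amplitude}
\[
Z(\Sigma)\in\bigotimes_{\text{outgoing}}H\otimes\bigotimes_{\text{incoming}}\ov H,
\]
satisfying the following conditions.
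\begin{enumerate}
\item[(Z1)] (\emph{Naturality}) $Z(\Sigma)$ is linear in the weight and invariant under isomorphisms.
\item[(Z2)] (\emph{Sewing}) If some circles of $\Sigma_1$ (possibly none) are sewn to circles of $\Sigma_2$, then $Z(\Sigma_1\cup\Sigma_2)$ is the corresponding contraction of $Z(\Sigma_1)$ with $Z(\Sigma_2)$.
\item[(Z3)] (\emph{Reflection}) $Z(\ov\Sigma)=\ov{Z(\Sigma)}$.
\item[(Z4)] (\emph{Vacuum}) For a fixed weight on $\D$, the vector $\Omega=Z(\D)$ has norm $1$. Weight $A(t)$ so that $A(t)\cup\D=\D$. Then $Z(A(t))=e^{-tD}$ for a self-adjoint operator $D\ge0$ with kernel $\C\Omega$.
\end{enumerate}
A \emph{symmetry} is a unitary operator on $H$ whose action on tensors fixes every $Z(\Sigma)$. The symmetries form the group $\G=\Aut\T$.
\end{definition}

The operator $D$ plays the role of $L(0)+\ov L(0)$. Its spectrum is discrete because $e^{-tD}$ is Hilbert--Schmidt. Sewing a surface to itself reduces to (Z2) after splitting off a collar. No further continuity in the moduli is part of the definition.

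A surface is \emph{round} if it is a sphere with round holes whose boundaries are parametrized by M\"obius transformations. We weight round surfaces so that $Z(\wh\Sigma)=1$. Capping all circles but one then gives the amplitude $\Omega$ or $\ov\Omega$. Hence this normalization is preserved by conjugation and by sewing two round surfaces along one circle.

Suppose that $\Sigma$ contains disjoint copies of $\D$ and $\ov\D$ in its interior. Replacing them by $A(t)$ gives a surface $\Sigma_t$. We say that a \emph{tube} of length $t$ has been attached, with these discs as its \emph{feet}. When there are several tubes, $t\to\infty$ means that all lengths tend to infinity. By (Z4),
\begin{equation}\label{eq:tube}
\lim_{t\to\infty}g\,e^{-tD}=\Omega\otimes\ov\Omega\quad\text{in }H\otimes\ov H,\qquad\text{for all }g\in\G.
\end{equation}

Now fix a connected CW complex $X$ with base point $x_0$, and a homomorphism $\rho:\pi_1(X,x_0)\to\G$. An \emph{$X$-surface} is a surface with a map to $X$, taken up to homotopy relative to the boundary. Each boundary circle is then labelled by a loop $\gamma:S^1\to X$. The circle is \emph{plain} if $\gamma$ is the constant loop $x_0$. We write $A_\gamma(t)$ for $A(t)$ with the map $z\mapsto\gamma(z/|z|)$. For a based loop $\ell$, we write $A^\ell(t)$ for $A(t)$ with the map that runs through $\ell$ along each radius. Tubes attached to $X$-surfaces are always of the form $A^\ell(t)$, with feet mapped to $x_0$.

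\begin{definition}\label{def:ext}
An \emph{extension of $\T$ over $(X,\rho)$} consists of a Hilbert space $H_\gamma$ for each loop $\gamma$, called a \emph{twisted sector}, and an amplitude for each $X$-surface. The amplitude has a factor $H_\gamma$ for each outgoing circle labelled $\gamma$, and a factor $\ov H_\gamma$ for each incoming one. We require (Z1)--(Z3) and the following conditions.
\begin{enumerate}
\item[(X1)] $H_{x_0}=H$, surfaces with the constant map $x_0$ have their original amplitudes, and $A^\ell(t)$ has amplitude $\rho(\ell)e^{-tD}$.
\item[(X2)] The ranges of the amplitudes of $A_\gamma(t)$, for $t>0$, span a dense subspace of $H_\gamma$.
\end{enumerate}
An \emph{isomorphism} of extensions is a family of unitaries between the twisted sectors that preserves amplitudes and is the identity on $H$.
\end{definition}

Regard loops as singular $1$-simplices. Let $\Lambda$ be the group of singular $2$-chains in $X$ whose boundary is an integer combination of loops, modulo boundaries of $3$-chains. The kernel of $\partial$ on $\Lambda$ is $H_2(X)$. An $X$-surface has a fundamental class $[\Sigma]\in\Lambda$, which is additive under sewing and satisfies $[\ov\Sigma]=-[\Sigma]$. We call $\Sigma$ \emph{null} if all its circles are plain and $[\wh\Sigma]=0$, the caps being mapped to $x_0$.

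A character of $H_2(X)$ extends to a character $\beta$ of $\Lambda$ with $\beta([\D])=1$. Multiplying each amplitude of an extension by $\beta([\Sigma])$ gives another extension. Two choices of $\beta$ differ by $u\circ\partial$, where $u$ is a character of the free abelian group on loops with $u(x_0)=1$. The two results are isomorphic, by rescaling each $H_\gamma$ by $u(\gamma)$. Thus $H^2(X,U(1))$ acts on the isomorphism classes of extensions. This action is \emph{discrete torsion}.

\section{Filled surfaces and the anomaly}\label{sec:anomaly}

\subsection{A heuristic argument}

A symmetry can be inserted along a closed curve. This assigns an amplitude to a bundle that becomes trivial after cutting along the meridians of a handlebody. If the predicted anomaly exists, then two handlebodies should give amplitudes that differ by the Dijkgraaf--Witten phase of their union. In particular, they should agree when the union bounds. We prove this last statement directly, and then use it to define the anomaly.

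\subsection{Handlebodies}

A \emph{flat surface} is a non-empty surface $\Sigma$ with a principal $\G$-bundle trivialized over each boundary circle. The bundle extends over $\wh\Sigma$. A \emph{filling} is a $3$-manifold $M$ with $\partial M=\wh\Sigma$, together with an extension of the bundle. Two fillings $M$ and $M'$ are \emph{equivalent} if $M\cup-M'$ is zero in $\Omega_3(B\G)=H_3(\G)$. When flat surfaces are sewn, their fillings are glued along the caps. Handlebodies are allowed to be disconnected.

A \emph{cut system} is a finite family of disjoint, analytically parametrized simple closed curves in the interior of $\Sigma$, such that each curve borders two different pieces and the bundle is trivial over every piece. Trivialize the bundle over each piece and contract the amplitudes of the pieces. In doing so, insert the transition element of $\G$ at every curve and every boundary circle. Since $\G$ fixes all amplitudes, the result does not depend on the chosen trivializations. By (Z2) it is unchanged when curves are added. Hence \emph{disjoint cut systems give the same result}.

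Let $N$ be a handlebody filling. A complete family of discs in $N$ gives a cut system, after an isotopy and after doubling each disc. We write $z(\Sigma,N)$ for the resulting amplitude.

\begin{lemma}\label{lem:handlebody}
The amplitude $z(\Sigma,N)$ is independent of the discs and has the following properties.
\begin{enumerate}
\item[(i)] It is compatible with sewing and conjugation.
\item[(ii)] If tubes are attached to $\Sigma$ and filled by $1$-handles attached to $N$, with any extension of the bundle, then the amplitude tends to $z(\Sigma,N)$ as $t\to\infty$.
\item[(iii)] Let $N$ be the boundary connected sum of $N_0$ and a solid torus $V$ over which the bundle is trivial. Then $z(\Sigma,N)$ is unchanged if $V$ is replaced by another solid torus with the same boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
An isotopy of the curves in $\wh\Sigma$ is a composition of small isotopies in $\Sigma$ and slides across caps. For each such move, there is a parallel cut system disjoint from both the old and the new one. Together with (T3), this proves independence of the discs.

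For (i), include the glued caps among the discs. Part (ii) follows from (i) and \eqref{eq:tube}. For (iii), cut along the disc separating $V$ from $N_0$ and apply (i). The bundle is trivial on the torus side, so the amplitude of that side can be computed with the empty cut system.
\end{proof}

\begin{proposition}\label{prop:bordism}
If $N_1$ and $N_2$ are equivalent handlebody fillings of $\Sigma$, then $z(\Sigma,N_1)=z(\Sigma,N_2)$.
\end{proposition}

\begin{proof}
Let $Y$ be a closed connected $3$-manifold with a $\G$-bundle. Call a Heegaard splitting $Y=N\cup-N'$ \emph{good} if $z(S,N)=z(S,N')$ for every flat surface $S$ with an identification $\wh S=\partial N$.

\textbf{Step 1.} \emph{A splitting is good if and only if its stabilization is good.} Stabilization takes place in a ball, where the bundle is trivial. A flat surface for the stabilized splitting can be cut along the neck into a flat surface for the original splitting and a holed torus with trivial bundle. The two solid tori give the holed torus the same amplitude. So goodness passes to the stabilization by Lemma~\ref{lem:handlebody}(i).

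Conversely, given a flat surface for the original splitting, join it by a tube to the torus obtained by closing up $A(1)$. This torus has amplitude $\Tr e^{-D}\neq0$. Letting $t\to\infty$ in the equality for the stabilized splitting gives the equality for the original one.

By (T2), goodness is therefore a property of $Y$ and its bundle.

\textbf{Step 2.} \emph{Goodness is preserved by surgery on a knot with trivial holonomy.} The knot exterior is the union of a handlebody $-N'$ and a collar of the boundary torus with $1$-handles attached. Slide the feet of these $1$-handles into a single disc. We obtain a splitting $Y=N\cup-N'$ in which $N$ is a boundary connected sum, one summand being a neighbourhood $V$ of the knot. Surgery replaces $V$ by another solid torus, so Lemma~\ref{lem:handlebody}(iii) applies.

\textbf{Step 3.} Now let $Y=N_1\cup-N_2$, which may be disconnected. By hypothesis $Y=\partial W$ for a $4$-manifold $W$ over which the bundle extends, and we may take $W$ connected. Choose a handle decomposition with one $0$-handle and no $4$-handle, and let $W_k$ be the union of the handles of index at most $k$.

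The manifold $\partial W_1$ is the double of a handlebody. It is good because the two halves have the same meridians. The $2$-handles are attached along knots with trivial holonomy, so $\partial W_2$ is good by Step~2.

Turning the $3$-handles upside down, we see that $\partial W_2$ is obtained from $Y$ by removing pairs of balls and inserting copies of $S^2\times[0,1]$. Move each ball so that $\Sigma$ cuts it in an equatorial disc. Then $\partial W_2$ has a splitting whose surface is $\wh\Sigma$ with tubes attached, and whose handlebodies are $N_1$ and $N_2$ with the corresponding $1$-handles attached. This splitting is good. Let $t\to\infty$ and apply Lemma~\ref{lem:handlebody}(ii).
\end{proof}

\subsection{Arbitrary fillings}

\begin{theorem}\label{thm:anomaly}
The amplitudes $z(\Sigma,M)$ extend to all fillings, compatibly with sewing and conjugation. There is a class $\omega\in H^3(\G,U(1))$ such that, for any two fillings of any flat surface,
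\begin{equation}\label{eq:anomaly}
z(\Sigma,M)=\omega(M\cup-M')\,z(\Sigma,M').
\end{equation}
\end{theorem}

\begin{proof}
By taking connected sums, replace $M$ with an equivalent filling that has no closed components. It has a handle decomposition without $3$-handles. Let $\tau$ be the family of cocores of the $2$-handles, with their ends moved into $\Sigma$. Drilling out these arcs leaves a handlebody $M_\tau$. This is a filling of $\Sigma_t$, where one tube with small feet is attached for each arc. Put
\[
v_\tau(t)=z(\Sigma_t,M_\tau).
\]
Let $v_{\tau'}(t')$ be defined in the same way from an equivalent filling $M'$. We claim that
\begin{equation}\label{eq:cauchy}
\|v_\tau(t)-v_{\tau'}(t')\|\to0\qquad\text{as }t,t'\to\infty.
\end{equation}
We may assume that every component of $\Sigma$ has boundary, since we can remove discs first and contract with $\Omega$ afterwards. Then $\Sigma\times[0,1]$, suitably oriented, is a handlebody filling of the double $\ov\Sigma\cup\Sigma$.

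Let $Q$ be obtained by gluing $M$ to $-M'$ along the caps only. This is another filling of the double. It is equivalent to $\Sigma\times[0,1]$, because the closed manifold formed from the two is $M\cup-M'$.

The number $\langle v_{\tau'}(t'),v_\tau(t)\rangle$ is the amplitude of the double with all tubes attached, filled by $Q$ with all arcs drilled out. This filling is equivalent to $Q$ with a $1$-handle attached for each tube. Indeed, fold each $1$-handle onto the neighbourhood of its arc. This maps the closed manifold formed from the two fillings to $Q$, compatibly with the bundles, and $H_3(Q)=0$.

By Proposition~\ref{prop:bordism}, we may therefore compute the inner product using $\Sigma\times[0,1]$ with $1$-handles attached. Lemma~\ref{lem:handlebody}(ii) gives
\begin{equation}\label{eq:norm}
\langle v_{\tau'}(t'),v_\tau(t)\rangle\longrightarrow z\bigl(\ov\Sigma\cup\Sigma,\ \Sigma\times[0,1]\bigr).
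\end{equation}
The same limit holds for the pairs $(\tau,\tau)$ and $(\tau',\tau')$, which proves \eqref{eq:cauchy}.

Hence $z(\Sigma,M):=\lim v_\tau(t)$ exists and depends only on the equivalence class of $M$. For a handlebody we may take $\tau$ empty. Families of arcs for two fillings combine to a family for the glued filling, so compatibility with sewing and conjugation passes to the limit.

Let $B^3$ be the ball filling $\D$. For a closed $3$-manifold $Y$ with a bundle, define
\[
\omega(Y)=\langle\Omega,z(\D,B^3\sqcup Y)\rangle.
\]
Grouping the filling $M\sqcup Y\sqcup B^3$ of $\Sigma\sqcup\D$ in two ways gives
\[
z(\Sigma,M\sqcup Y)\otimes\Omega=z(\Sigma,M)\otimes z(\D,B^3\sqcup Y).
\]
Thus $z(\Sigma,M\sqcup Y)=\omega(Y)z(\Sigma,M)$, and $\omega$ is multiplicative on $H_3(\G)$. By \eqref{eq:norm}, the norm of $z(\Sigma,M)$ is the same for all fillings, so $|\omega(Y)|=1$. Finally, any filling $M$ is equivalent to $M'\sqcup(M\cup-M')$, which gives \eqref{eq:anomaly}.
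\end{proof}

An $X$-surface with plain boundary is a flat surface by means of $\rho$. By (T1), it has a filling \emph{over $X$}, that is, one to which the map extends, exactly when it is null.

\begin{proposition}\label{prop:necessary}
In any extension over $(X,\rho)$, the amplitude of a null surface $\Sigma$ equals $z(\Sigma,M)$ for every filling $M$ over $X$. In particular, an extension can exist only if $\rho^*\omega=0$.
\end{proposition}

\begin{proof}
Suppose first that $M$ is a handlebody. Write it as a union of balls and thickened discs, including a collar of each cap. After a homotopy relative to the caps, the balls map to $x_0$ and each thickened disc maps through its core. The claim now follows from (X1) and (Z2).

For general $M$, homotope the map so that the neighbourhood of each arc of $\tau$ maps through a based loop. Apply the handlebody case to $M_\tau$ and let $t\to\infty$, using (X1) and \eqref{eq:tube}. For the last assertion, compare the fillings $B^3$ and $B^3\sqcup Y$ of $\D$, where $Y$ is any closed $3$-manifold over $X$.
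\end{proof}

\section{Reflection positivity}\label{sec:positivity}

In this section we \emph{assume that $\rho^*\omega=0$}. For a null surface, put $Z(\Sigma)=z(\Sigma,M)$ with any filling $M$ over $X$; the empty surface has its weight as amplitude. By Theorem~\ref{thm:anomaly}, this is well defined and satisfies (Z1)--(Z3) and (X1) on null surfaces.

We now allow an $X$-surface to be \emph{decorated}. This means that it has extra plain circles, each carrying a vector to be contracted there. Such circles are not counted as boundary, and they are capped when we compute the class.

Let $\Gamma$ be a finite indexed family of loops, each marked as incoming or outgoing, and let $\alpha\in\Lambda$. On the span of the decorated $X$-surfaces with boundary $\Gamma$ and class $\alpha$, we have the Hermitian form
\begin{equation}\label{eq:form}
\langle\Sigma',\Sigma\rangle=Z(\ov{\Sigma'}\cup_\Gamma\Sigma).
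\end{equation}

\begin{lemma}\label{lem:positive}
The form \eqref{eq:form} is positive semidefinite. Furthermore, every class in $H_2(X)$ is $[\wh R]$ for some $X$-surface $R$ whose boundary is one plain circle and which satisfies $Z(\ov R\cup R)\neq0$.
\end{lemma}

\begin{proof}
Adding a disjoint copy of $\D$ does not change the form, so we may assume that $\Gamma$ is non-empty. Let $\Sigma_1,\dots,\Sigma_n$ have boundary $\Gamma$ and class $\alpha$. For small $\epsilon$, each $\Sigma_i$ is a surface $\Sigma_i'$ with collars $A_\gamma(\epsilon)$ attached, for $\gamma\in\Gamma$.

Let $E$ be a connected smooth surface over $X$ with boundary $\ov\Gamma$. Remove a disc mapped to $x_0$, and call the new plain circle $c$. What remains is a collar of $\ov\Gamma$ with bands attached. We give it a complex structure in which the bands are long.

To do so, let $C$ be the disjoint union of the annuli $A(2\epsilon)$, one for each $\gamma\in\Gamma$, with the reflection in the middle circles. Attach one tube for each band, with feet centred on the middle circles in the same cyclic order as the ends of the bands. At the two feet of a tube, use coordinates $z$ and $w$ in which the reflection is complex conjugation and the chosen half of $C$ is $\operatorname{Im}z>0$, respectively $\operatorname{Im}w<0$. The tube is $zw=e^{-t}$. So the reflection extends to $C_t$, and its fixed set is an analytic circle that separates $C_t$ into two halves. The chosen half $R_t$ is diffeomorphic to $E$ minus the disc. After choosing a weight on $R_t$, we have
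\[
C_t=\kappa_t\,(\ov{R_t}\cup_cR_t)
\]
for a scalar $\kappa_t\ne0$ that does not depend on any map to $X$.

Give $R_t$ the map coming from $E$. Relative to $\ov\Gamma$, it is homotopic to a map that equals $x_0$ near the feet and runs through a loop along each band. Doubling this homotopy identifies $C_t$, as an $X$-surface, with the annuli $A_\gamma(2\epsilon)$ joined by tubes $A^\ell(t)$. Here we use that a homotopy followed by its reverse is trivial relative to the boundary.

Choose $E$ of class $-\alpha$; for instance, cap the decorations of $\ov{\Sigma_1}$ and connect its components. Then $\Sigma_i'\cup R_t$ is null, and it defines a vector $\xi_i(t)\in H$. By (Z2) and \eqref{eq:tube},
\begin{equation}\label{eq:gram}
\kappa_t\langle\xi_j(t),\xi_i(t)\rangle=Z(\ov{\Sigma_j'}\cup C_t\cup\Sigma_i')\longrightarrow\langle\Sigma_j,\Sigma_i\rangle.
\end{equation}
Apply the same formula with constant maps and with a union of discs in place of $\Sigma_i$ and $\Sigma_j$. The limit is then $1$, so $\kappa_t/|\kappa_t|\to1$. Hence the matrix on the right of \eqref{eq:gram} is a limit of positive semidefinite matrices.

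For the second assertion, take $\Sigma_1=\D$ and choose $E$ so that $\D\cup E$ has the given class. Put $R=\Sigma_1'\cup R_t$. Then $\kappa_tZ(\ov R\cup R)\to1$.
\end{proof}

Let $K(\Gamma,\alpha)$ be the Hilbert space obtained from \eqref{eq:form} by dividing out the vectors of length zero and completing. The map $Z$ identifies $K(\emptyset,0)$ with $\C$. Conjugation and reindexing of boundary circles are isometric, and
\[
\langle u'\sqcup v',u\sqcup v\rangle=\langle u',u\rangle\langle v',v\rangle
\]
when $u,u'$ lie in one such space and $v,v'$ lie in another.

\begin{lemma}\label{lem:bounds}
\textup{(i)} Sewing extends to bilinear maps
\[
K(\Gamma_1\sqcup\Delta,\alpha_1)\times K(\ov\Delta\sqcup\Gamma_2,\alpha_2)\to K(\Gamma_1\sqcup\Gamma_2,\alpha_1+\alpha_2)
\]
with $\|u\cup_\Delta v\|\le\|u\|\,\|v\|$.

\textup{(ii)} Let $\Sigma$ have boundary $\Gamma\sqcup\Pi$, with $\Pi$ plain. Write $\Sigma(w)$ for $\Sigma$ decorated by a tensor $w$ along $\Pi$. Then $w\mapsto\Sigma(w)$ extends continuously to the completed tensor product, and $\Sigma(Z(E))=\Sigma\cup_\Pi E$ for every null surface $E$ with boundary $\ov\Pi$.
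\end{lemma}

\begin{proof}
(i) The boundary of $u\sqcup\ov v$ contains two copies of $\Delta$. Let $s$ exchange them. Then
\[
\|u\cup_\Delta v\|^2=\langle u\sqcup\ov v,\ s(u\sqcup\ov v)\rangle\le\|u\|^2\|v\|^2,
\]
since the first two expressions are amplitudes of the same closed surfaces.

(ii) By (Z2), the inner product $\langle\Sigma(w'),\Sigma(w)\rangle$ is the contraction of the fixed tensor $Z(\ov\Sigma\cup_\Gamma\Sigma)$ with $\ov{w'}\otimes w$. The same formula, with $Z(E)$ in place of $w$ or $w'$, computes the inner products involving $\Sigma\cup_\Pi E$.
\end{proof}

Fix a loop $\gamma$, and let $B_\gamma=K(\gamma\sqcup\ov\gamma,0)$ be the space with one outgoing and one incoming circle labelled $\gamma$. Composition makes it a Banach algebra. Conjugation gives an isometric involution $a\mapsto a^*$ with
\begin{equation}\label{eq:Hstar}
\langle ab,c\rangle=\langle b,a^*c\rangle=\langle a,cb^*\rangle.
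\end{equation}
Write $u\boxtimes v$ for $u\sqcup v$ with the indices of the two incoming circles exchanged. Following the circles around gives
\begin{equation}\label{eq:cross}
\langle u\boxtimes v,\ a\sqcup b\rangle=\langle u,av^*b\rangle.
\end{equation}

\begin{lemma}\label{lem:cross}
For all $a,b\in B_\gamma$, the vector $a\sqcup b$ lies in the closed span of the vectors $u\boxtimes v$, where $u$ and $v$ are decorated surfaces in $B_\gamma$.
\end{lemma}

\begin{proof}
We may assume that $a$ and $b$ are surfaces. Take collars $A_\gamma(\epsilon)$ of the outgoing circle of $a$ and of the incoming circle of $b$. Fix a path from $\gamma(1)$ to $x_0$, and push a small disc in each collar to $x_0$ along this path. Join these discs by a tube with the constant map. The resulting surfaces $\Sigma_t$ converge to $a\sqcup b$, by Lemma~\ref{lem:bounds}(ii) and \eqref{eq:tube}.

The two collars and the tube form a sphere with four holes. Its map to $X$ factors through the graph formed by $S^1$ and the path. Choose an analytic curve $c$ in this sphere that separates the outgoing circle of $a$ and the incoming circle of $b$ from the other two circles. Its winding number in the graph is $1-1=0$. So, after a homotopy within the graph, an annulus $A(\delta)$ around $c$ maps to $x_0$.

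Removing this annulus separates $\Sigma_t$ into a pair of pants and the remainder. The capped pair of pants has class $0$, because it maps through a graph. Hence the capped remainder also has class $0$. Now expand $e^{-\delta D}$ in an eigenbasis. By Lemma~\ref{lem:bounds}(ii), this writes $\Sigma_t$ as a convergent sum of vectors $u\boxtimes v$.
\end{proof}

\begin{proposition}\label{prop:projection}
There is an element $p_\gamma\in B_\gamma$ such that
\[
p_\gamma=p_\gamma^*=p_\gamma^2,\qquad\|p_\gamma\|=1,\qquad p_\gamma\boxtimes p_\gamma=p_\gamma\sqcup p_\gamma.
\]
\end{proposition}

\begin{proof}
We first show that $B_\gamma\ne0$. Let $g\in\G$ be the holonomy of $\gamma$. The double of $A_\gamma(t/2)$ is a rectangular torus. It bounds a solid torus over $X$ whose meridians are the radial circles. Cutting along a meridian gives
\begin{equation}\label{eq:torus}
\|A_\gamma(t/2)\|^2=\kappa(t)\Tr_H\bigl(g^{\pm1}e^{-4\pi^2D/t}\bigr),
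\end{equation}
where $\kappa(t)\ne0$ compares two weights on the torus and does not depend on $\gamma$. The trace tends to $1$ as $t\to0$.

Let $\{e_i\}$ be an orthonormal basis of $B_\gamma$. The vectors $e_i\boxtimes e_j^*$ are orthonormal. So Lemma~\ref{lem:cross}, equation \eqref{eq:cross} and Parseval's identity give
\begin{equation}\label{eq:parseval}
\sum_j\|ae_jb\|^2=\|a\|^2\|b\|^2.
\end{equation}
In particular, $aB_\gamma=0$ only for $a=0$. Ambrose's structure theorem \cite{Am} applies to any non-zero Banach algebra $B$ that has this property, has a Hilbert space norm, and satisfies \eqref{eq:Hstar}. It provides a self-adjoint idempotent $p\ne0$ with $pBp=\C p$.

For such a $p$ in $B_\gamma$, the map $v\mapsto pvp$ is an orthogonal projection of rank one. Thus \eqref{eq:parseval} gives $\|p\|=1$. By \eqref{eq:cross}, the unit vectors $p\boxtimes p$ and $p\sqcup p$ have inner product $1$, so they are equal.
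\end{proof}

\section{Existence and classification of twisted sectors}\label{sec:sectors}

A single twisted circle need not bound a surface, and a closed surface need not bound a $3$-manifold. We deal with both problems at once, by treating $p_\gamma$ as the projection onto a state that has yet to be constructed. We continue to assume that $\rho^*\omega=0$, and we fix $p_\gamma$ for every loop $\gamma$.

A \emph{surface with sources} is a decorated $X$-surface in which some boundary circles are declared to be \emph{sources}. The sources are unordered and are not capped when we compute the class. The other circles form the \emph{free boundary}. Let $\mathcal M$ be the commutative monoid, under disjoint union, of the isomorphism classes of surfaces with sources and no free boundary. It contains $\C^\times$ as the weights on the empty surface.

If $S\in\mathcal M$ has class $0$, then each loop labels as many incoming sources as outgoing ones. Match them, sew a copy of $p_\gamma$ into each matched pair, and call the result $\varphi(S)\in K(\emptyset,0)=\C$. By Proposition~\ref{prop:projection}, this does not depend on the matching. So $\varphi$ is multiplicative and commutes with conjugation.

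Let $x$ be a linear combination of surfaces with the same free boundary $\Gamma$, the same sources $\Delta$ and the same class $\alpha$. Matching each source with its mirror image gives
\begin{equation}\label{eq:phi}
\varphi(\ov x\cup_\Gamma x)=\|p_\Delta x\|^2\le\|x\|^2.
\end{equation}
Here $p_\Delta$ sews a copy of $p_\gamma$ to each source, and the norms are those of $K(\Gamma\sqcup\Delta,\alpha)$.

\begin{lemma}\label{lem:Phi}
The function $\varphi$ extends to a multiplicative function $\Phi:\mathcal M\to\C$ that commutes with conjugation. Any other such extension is $S\mapsto\beta([S])\Phi(S)$ for a character $\beta$ of $\Lambda$.
\end{lemma}

\begin{proof}
The function $n(S)=\varphi(\ov S\sqcup S)$ is multiplicative, and it is non-negative by \eqref{eq:phi}. Among the elements with $n=1$, identify $S$ and $S'$ if $[S]=[S']$ and $\varphi(\ov{S'}\sqcup S)=1$. The quotient is an abelian group in which $\ov S$ is inverse to $S$. The map $\varphi$ identifies its subgroup of class $0$ with $U(1)$. Extend this to a character $\chi$ of the whole group. Then put $\Phi(S)=n(S)^{1/2}\chi\bigl(n(S)^{-1/2}S\bigr)$ if $n(S)\neq0$, and $\Phi(S)=0$ otherwise.

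Any extension $\Phi'$ satisfies $\ov{\Phi'(S')}\Phi'(S)=\varphi(\ov{S'}\sqcup S)$ whenever $[S]=[S']$. Hence $|\Phi'|=|\Phi|$, and where these are non-zero, the ratio $\Phi'/\Phi$ depends only on the class. It is a character of the subgroup $\Lambda'=\{[S]:n(S)\ne0\}$, and we extend it to $\Lambda$.
\end{proof}

Fix such a function $\Phi$. On the span of all surfaces with sources and free boundary $\Gamma$, of any class, define
\begin{equation}\label{eq:newform}
(\Sigma',\Sigma)=\Phi(\ov{\Sigma'}\cup_\Gamma\Sigma).
\end{equation}

\begin{proposition}\label{prop:construct}
The form \eqref{eq:newform} is positive semidefinite. Let $H^\Phi(\Gamma)$ be the associated Hilbert space, and let $H^\Phi_\gamma$ be this space for one outgoing circle labelled $\gamma$. Then $H^\Phi(\Gamma)$ is the tensor product of the spaces $H^\Phi_\gamma$ and their conjugates, and the vectors represented by $X$-surfaces form an extension of $\T$ over $(X,\rho)$.
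\end{proposition}

\begin{proof}
Since surfaces span a dense subspace of $B_\gamma$, we can choose a surface $b_\gamma\in B_\gamma$ with $\langle p_\gamma,b_\gamma\rangle=1$. When both of its circles are sources, $\Phi(b_\gamma)=1$.

\textbf{Positivity.} Surfaces whose classes lie in different cosets of $\Lambda'$ are orthogonal. So consider finitely many surfaces with classes in one coset. Adding a disjoint $S\in\mathcal M$ with $\Phi(S)=1$ does not change any inner product. In this way we first make the classes equal. We then make the families of sources equal by adding copies of the $b_\gamma$. Now \eqref{eq:phi} gives positivity. It also shows that declaring $\Delta$ to be sources defines a bounded map
\begin{equation}\label{eq:bounded}
K(\Gamma\sqcup\Delta,\alpha)\to H^\Phi(\Gamma).
\end{equation}

\textbf{Factorization.} Since $\Phi$ is multiplicative and commutes with conjugation, we have $H^\Phi(\emptyset)=\C$ and $H^\Phi(\ov\Gamma)=\ov{H^\Phi(\Gamma)}$, and disjoint union gives isometries
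\[
H^\Phi(\Gamma_1)\otimes H^\Phi(\Gamma_2)\to H^\Phi(\Gamma_1\sqcup\Gamma_2).
\]
By induction and conjugation, it suffices to prove surjectivity when $\Gamma_1$ is one outgoing circle $\gamma$. Write a given surface as $\Sigma=A_\gamma(\epsilon)\cup\Sigma'$. It represents the same vector as $\Sigma\sqcup b_\gamma$. Apply Lemma~\ref{lem:cross} to $A_\gamma(\epsilon)\sqcup b_\gamma$ and sew to $\Sigma'$. By Lemma~\ref{lem:bounds}(i) and \eqref{eq:bounded}, the vector $\Sigma$ is a limit of combinations of surfaces $u\sqcup(v\cup\Sigma')$. The incoming circle of $u$ and the outgoing circle of $v$ are sources. So $u$ has free boundary $\Gamma_1$ and $v\cup\Sigma'$ has free boundary $\Gamma_2$, as required.

\textbf{Sewing.} Conditions (Z1) and (Z3) are immediate. Let $\Sigma_1$ and $\Sigma_2$ have free boundaries $\Gamma_1\sqcup\Delta$ and $\ov\Delta\sqcup\Gamma_2$, and let $x_i$ be a surface with free boundary $\Gamma_i$. For every $y$ with free boundary $\Delta$, we have
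\[
(y,\ov{x_1}\cup\Sigma_1)=(x_1\sqcup y,\Sigma_1).
\]
So $\ov{x_1}\cup\Sigma_1$ represents the contraction of $\Sigma_1$ with $\ov{x_1}$, and similarly for $\ov{x_2}\cup\Sigma_2$. By \eqref{eq:newform}, the contraction of these two vectors along $\Delta$ is $(x_1\sqcup x_2,\Sigma_1\cup\Sigma_2)$. The vectors $x_1\sqcup x_2$ span a dense subspace, so (Z2) holds, even for surfaces with sources. Since every surface has a collar, (X2) follows.

\textbf{The untwisted sector.} Send $e^{-tD}v$ to $A(t)$ decorated by $v$ at its incoming circle. This defines an isometry $H\to H^\Phi_{x_0}$. To see that it is onto, take a surface with one plain free circle. Remove an annulus from the middle of its collar and apply Lemma~\ref{lem:bounds}(ii) and \eqref{eq:bounded}. This writes the surface as a convergent sum of decorated annuli multiplied by elements of $\mathcal M$, and the latter act as scalars. Finally, pairing with decorated annuli shows that a null surface $\Sigma$ represents $Z(\Sigma)$. This gives (X1).
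\end{proof}

We can now prove our main theorem.

\begin{theorem}[Existence and classification of equivariant extensions]\label{thm:main}
Let $\T$ be a compact unitary conformal field theory, with anomaly $\omega\in H^3(\Aut\T,U(1))$. Let $X$ be a connected CW complex and let $\rho:\pi_1(X,x_0)\to\Aut\T$ be a homomorphism.
\begin{enumerate}
\item[(1)] An extension of $\T$ over $(X,\rho)$ exists if and only if $\rho^*\omega=0$ in $H^3(X,U(1))$.
\item[(2)] In that case $H^2(X,U(1))$ acts freely and transitively on the isomorphism classes of extensions, and every twisted sector is non-zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Propositions~\ref{prop:necessary} and~\ref{prop:construct}.

Let $(H'_\gamma,Z')$ be any extension. By Proposition~\ref{prop:necessary}, $Z'$ agrees with $Z$ on null surfaces. So $Z'$ embeds each $K(\Gamma,\alpha)$ isometrically into the corresponding tensor product of twisted sectors, compatibly with sewing and conjugation. The image of $p_\gamma$ is an orthogonal projection of Hilbert--Schmidt norm $1$. It is therefore the projection onto a unit vector $\sigma_\gamma\in H'_\gamma$, and in particular $H'_\gamma\neq0$.

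Inserting $\sigma_\gamma$ or $\ov\sigma_\gamma$ at each source defines a function $\Phi'$ as in Lemma~\ref{lem:Phi}. It also defines isometries from the spaces $H^{\Phi'}(\Gamma)$ into the tensor products of the $H'_\gamma$, which preserve amplitudes. By factorization, these are tensor products of isometries $H_\gamma^{\Phi'}\to H'_\gamma$. Hence the range of $Z'(A_\gamma(t))$ lies in the image of $H_\gamma^{\Phi'}$, and (X2) shows that the isometries are onto. So the given extension is isomorphic to the one constructed from $\Phi'$.

By Lemma~\ref{lem:Phi}, $\Phi'=\beta\Phi$. Changing the phase of $\sigma_{x_0}$, we can arrange that $\beta([\D])=1$. Then $\Sigma\mapsto\beta([\Sigma])\Sigma$ defines unitaries $H^{\Phi'}_\gamma\to H^\Phi_\gamma$, equal to the identity on $H$. They identify the extension for $\Phi'$ with the twist by $\beta$ of the extension for $\Phi$. This proves transitivity.

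An isomorphism of extensions preserves the amplitudes of surfaces with plain boundary. By Lemma~\ref{lem:positive}, every class in $H_2(X)$ is represented by such a surface with non-zero amplitude. Hence the action is free.
\end{proof}

\section{Positive energy and orbifolds for finite groups}\label{sec:orbifold}

From here on, $Z$ denotes the amplitudes of an extension. For the orbifold to satisfy (Z4), the twisted sectors must not contain a second vacuum.

\begin{proposition}\label{prop:energy}
Let $\gamma$ be a loop with holonomy $g\in\G$. Then $Z(A_\gamma(t))=e^{-tD_\gamma}$ for a self-adjoint operator $D_\gamma\ge0$ with discrete spectrum, and
\begin{equation}\label{eq:S}
\frac{\Tr_{H_\gamma}e^{-tD_\gamma}}{\Tr_He^{-tD}}=\frac{\Tr_Hg\,e^{-sD}}{\Tr_He^{-sD}}\qquad\text{whenever }s,t>0\text{ and }st=4\pi^2.
\end{equation}
If $g\ne1$, then $\ker D_\gamma=0$.
\end{proposition}

\begin{proof}
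The operators $Z(A_\gamma(t))$ form a semigroup of positive trace class operators, whose traces are given by \eqref{eq:torus}. The constant loop determines $\kappa(t)$. This gives \eqref{eq:S} with $Z(A_\gamma(t))$ in place of $e^{-tD_\gamma}$; the sign in $g^{\pm1}$ does not matter because the trace is real. In particular,
\[
\Tr Z(A_\gamma(t))\le\Tr e^{-tD}.
\]
On a common eigenvector, the eigenvalue is a multiplicative function of $t$. It is non-zero by (X2) and locally bounded by this inequality, so it is an exponential. Letting $t\to\infty$ shows that $D_\gamma\ge0$ and $\dim\ker D_\gamma\le1$.

Suppose that $\ker D_\gamma$ contains a unit vector $\sigma$. By \eqref{eq:S}, we may assume that $\gamma$ is based at $x_0$. All maps to $X$ below have the form $\gamma\circ f$, where $f$ is a map to $S^1$. It is the identity on circles labelled $\gamma$ and equals $1$ on plain circles.

\textbf{Step 1.} \emph{Let $A$ be a round annulus with one incoming and one outgoing circle labelled $\gamma$, with any $f$. Then $Z(A)\sigma$ is a phase times $\sigma$.}

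A M\"obius transformation makes the two circles concentric, of radii $e^{-t}$ and $1$. Cut along the middle circle, parametrized by angle, after making $f$ the identity there. This writes $Z(A)=T_1T_2$. Doubling the two halves gives $T_1^*T_1=T_2T_2^*=e^{-tD_\gamma}$. Hence
\[
\Tr\bigl(Z(A)^*Z(A)\bigr)^n=\Tr e^{-2ntD_\gamma}\qquad\text{for all }n\ge1,
\]
and so $\|Z(A)\|=1$. The same applies to $e^{-rD_\gamma}Z(A)e^{-rD_\gamma}$. Letting $r\to\infty$ gives $|\langle\sigma,Z(A)\sigma\rangle|=1$, which proves the claim.

Now consider a round surface with $\sigma$ or $\ov\sigma$ inserted at a hole. By Step~1, shrinking or enlarging this hole changes the amplitude only by a phase. By repeating these moves, we can carry the hole along any path.

\textbf{Step 2.} Let $P$ be the disc with two round holes, carrying $\sigma$ and $\ov\sigma$, and with plain outer boundary. Let $\eta\in H$ be its amplitude. Step~1 gives $|\langle\Omega,\eta\rangle|=1$. The vector $e^{-rD}\eta$ is obtained by moving the two holes, so it has the same norm as $\eta$. By (Z4), $\eta$ is a phase times $\Omega$.

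\textbf{Step 3.} Replace a small round disc in the plain annulus $A(t)$ by $P$. By Step~2, the amplitude is a phase times $e^{-tD}$. Carry one of the two holes once around the annulus. We obtain the same surface with a new map $f'$, and the amplitude is still a phase times $e^{-tD}$.

On a planar surface, two maps to $S^1$ with the same boundary values differ, up to homotopy, by radial windings across the boundary collars. At the two holes, such windings contribute phases by Step~1. At the plain circles they contribute powers of $g$, by (X1). Along an arc that joins the plain circles and avoids $P$, the winding numbers of $f$ and $f'$ differ by $\pm1$. So the new amplitude is also a phase times $g^{\pm1}e^{-tD}$. Therefore $g$ is a scalar, and $g\Omega=\Omega$ gives $g=1$.
\end{proof}

Let $G\subseteq\G$ be a finite subgroup with $\omega|_G=0$, and choose an extension over $BG$. Represent each $g\in G$ by a based loop, constant for $g=1$, and write $H_g$ and $D_g$ for its sector and energy operator.

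A \emph{marked bundle} on $\Sigma$ is a $G$-bundle with a chosen point in the fibre over $1\in S^1$ on each boundary circle. Isomorphism classes of marked bundles $P$ correspond to relative homotopy classes of maps to $BG$ whose boundary loops are among the chosen ones. So they have amplitudes $Z(\Sigma,P)$.

Consider $A(t)$ with incoming holonomy $g$ and radial transport $h$. Its amplitude $T:H_g\to H_{hgh^{-1}}$ satisfies $T^*T=e^{-2tD_g}$ and $TT^*=e^{-2tD_{hgh^{-1}}}$. Hence $T=U_he^{-tD_g}$ with $U_h$ unitary. Composing annuli shows that $U_h$ is independent of $t$ and intertwines the energy operators, and that $h\mapsto U_h$ is a representation of $G$ on $\bigoplus_gH_g$.

\begin{theorem}[The orbifold construction]\label{thm:orbifold}
Let $\T$ be a compact unitary conformal field theory, and let $G$ be a finite subgroup of $\Aut\T$ with $\omega|_G=0$. For each extension over $BG$, the formulas
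\begin{equation}\label{eq:orbifold}
H^{\mathrm{orb}}=\Bigl(\bigoplus_{g\in G}H_g\Bigr)^{G},\qquad
Z^{\mathrm{orb}}(\Sigma)=|G|^{(\chi(\Sigma)-b(\Sigma))/2}\sum_{P}\frac{Z(\Sigma,P)}{|\Aut P|}
\end{equation}
define a compact unitary conformal field theory $\T/G$ with the same conformal anomaly as $\T$. Here $\chi(\Sigma)$ is the Euler characteristic, $b(\Sigma)$ is the number of boundary circles, and $P$ runs over the isomorphism classes of marked bundles.
\end{theorem}

\begin{proof}
Splitting off a collar shows that a change of marking on one circle acts on the corresponding tensor factor by some $U_h$ or its conjugate. Hence $Z^{\mathrm{orb}}(\Sigma)$ is $G$-invariant in each factor. Conditions (Z1) and (Z3) are inherited from the extension.

Let $\Sigma=\Sigma_1\cup\Sigma_2$ be sewn along $k$ circles. Pairs of marked bundles with matching holonomies form a groupoid. It is equivalent to the groupoid of marked bundles on $\Sigma$ with $k$ additional markings. So, by (Z2) for the extension, the contraction of the sums for $\Sigma_1$ and $\Sigma_2$ in \eqref{eq:orbifold} is $|G|^k$ times the sum for $\Sigma$. The prefactors cancel $|G|^k$, since $\chi$ is additive and $b(\Sigma_1)+b(\Sigma_2)=b(\Sigma)+2k$. This proves (Z2).

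Finally, $Z^{\mathrm{orb}}(\D)=\Omega$ and
\[
Z^{\mathrm{orb}}(A(t))=\frac1{|G|}\sum_{h\in G}U_h\bigoplus_{g\in G}e^{-tD_g}.
\]
So the energy operator is the restriction of $\bigoplus_gD_g$ to $H^{\mathrm{orb}}$. By Proposition~\ref{prop:energy}, it is non-negative with kernel $\C\Omega$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Take $X=S^1$. Both $H^3(X,U(1))$ and $H^2(X,U(1))$ vanish. So every symmetry $g$, of finite or infinite order, has a canonical twisted sector, and its character is given by \eqref{eq:S}. For commuting symmetries $g$ and $h$, take $X=S^1\times S^1$. Again there is no obstruction. A torus with holonomies $g$ and $h$ then has a single amplitude, which is a trace over a twisted sector in whichever direction the torus is cut. This is the modular covariance of twisted traces, here without rationality.
\end{example}

\begin{example}
Let $X$ be the $2$-skeleton of $B\G$. Then $H^3(X,U(1))=0$, and every $\G$-bundle on a surface comes from a map to $X$. So one extension contains twisted sectors for all symmetries at once. Let $P_1,\dots,P_N$ be pairs of pants over $X$, sewn in a chain, and put $\mathcal Y_j(w)=Z(P_j)(w\otimes\,\cdot\,)$. These operators are Hilbert--Schmidt. Hence, for any states $w_0,\dots,w_{N+1}$, the multi-series
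\[
\sum_{e_1,\dots,e_{N-1}}\langle w_0,\mathcal Y_1(w_1)e_1\rangle\langle e_1,\mathcal Y_2(w_2)e_2\rangle\cdots\langle e_{N-1},\mathcal Y_N(w_N)w_{N+1}\rangle
\]
over orthonormal bases of the intermediate twisted sectors converges absolutely. Its sum depends only on the sewn $X$-surface and the states. This is the counterpart, for full theories and arbitrary symmetries, of the convergence property in \cite{Ta} and of the associativity discussed in \cite{Hu}.
\end{example}

\begin{example}
The amplitudes $z(\Sigma,M)$ are multiplicative under tensor products of theories, so anomalies add. For a finite subgroup $G$ of $\Aut\T$, the group $H^3(G,U(1))$ is annihilated by $|G|$. Therefore the diagonal orbifold $\T^{\otimes n}/G$ exists whenever $|G|$ divides $n$, for every compact unitary theory $\T$.
\end{example}

\end{document}
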